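\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{Non-averaging sets in arbitrary boxes: size, number and shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a set non-averaging when none of its points is the mean of some of the others. We prove that $\{1,\dots,n\}$ has $2^{\Theta(n^{1/4})}$ non-averaging subsets. For every box in $\Z^d$, whatever its side lengths, we determine up to constant factors both the largest size of a non-averaging subset and the logarithm of the number of such subsets. For $d\ge3$ we also obtain an asymptotic formula for the largest size in a dilated convex body, and describe the limit shapes of the extremal sets.
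\end{abstract}

\maketitle

\section{Introduction}

A finite set $A\subset\R^d$ is \emph{non-averaging} when no $a\in A$ is the mean of a nonempty subset of $A\setminus\{a\}$. For a finite set $Y$, let $h(Y)$ be the largest size of a non-averaging subset of $Y$, and let $\mathcal N(Y)$ be the number of such subsets.

The problem of estimating $h([n])$ goes back to Straus \cite{Str} and to Erd\H os and Straus \cite{EStr}. Bosznay \cite{Bosz}, improving on Abbott \cite{Abb}, projected a parabola into the integers to get $h([n])\gg n^{1/4}$. The upper bound was lowered from $O(n^{2/3})$ to $n^{1/2+o(1)}$ by Erd\H os and S\'ark\"ozy \cite{ES}, and then to $n^{\sqrt2-1+o(1)}$ by Conlon, Fox and Pham \cite{CFP}. Pham and Zakharov \cite[Theorem 2]{PZ} found the correct exponent. They proved that every box $B\subset\Z^d$ satisfies
\begin{equation}\label{PZ}
h(B)\ll_{d,\eps}|B|^{\alpha_d+\eps},\qquad \alpha_1=\frac14,\quad \alpha_d=\frac{d-1}{d+1}\quad(d\ge2),
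\end{equation}
for every $\eps>0$. They also asked for more precise bounds and for the structure of extremal sets. Our first result bounds the number of non-averaging sets, with no loss in the exponent.

\begin{theorem}\label{thm:count}
The number of non-averaging subsets of $[n]$ is $2^{\Theta(n^{1/4})}$.
\end{theorem}

Since $\mathcal N\ge2^h$, this contains the bound $h([n])\ll n^{1/4}$. That bound alone would give only $\log\mathcal N([n])\ll n^{1/4}\log n$. Counting questions of this kind were popularized by Cameron and Erd\H os \cite{CE}. For lattice polytopes, the corresponding bounds on size and number are due to Andrews \cite{And} and to B\'ar\'any and Vershik \cite{BV}.

The exponent in \eqref{PZ} is attained by cubes, but not by all boxes. Theorem \ref{thm:count} is a special case of a formula which is sharp for every box.

\begin{theorem}\label{thm:box}
Let $B=[n_1]\times\dots\times[n_d]$ with $n_1\ge\dots\ge n_d\ge1$, put $n_i=1$ for $i>d$, and let
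\[
D(B)=\max\Big\{(n_1^3n_2n_3)^{1/4},\ \max_{2\le j\le d}(n_1\cdots n_j)^{2/(j+1)}\Big\}.
\]
Then $h(B)\asymp_d\log\mathcal N(B)\asymp_d|B|/D(B)$.
\end{theorem}

For example, $h([n^8]\times[n])\asymp n^{11/4}$, whereas \eqref{PZ}, applied to the box or to its rows, gives $n^{3+o(1)}$.

The upper bounds come from a structural statement. Say that a finite set $Y$ has \emph{weight} $W$, with exponent $C$, if the following holds for each $\delta\in(0,1/2]$. There is a family of at most $e^{\delta W}$ sets, each of size at most $\delta^{-C}W$, such that every non-averaging subset of $Y$ has all but at most $\delta W$ of its points in one member of the family. We call these sets \emph{containers}, borrowing the language of \cite{BMS,ST}.

\begin{theorem}\label{thm:cont}
Every box $B\subset\Z^d$ has weight $|B|/D(B)$, with an exponent depending only on $d$.
\end{theorem}

From dimension three on, we can go past the order of magnitude. The \emph{affine surface area measure} of a convex body $K\subset\R^d$ equals $(\det D^2f)^{1/(d+1)}dx$ wherever $\partial K$ is the graph of a convex function $f$ in orthonormal coordinates. Write $\Omega(K)$ for its total mass; see \cite{Sch}.

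\begin{theorem}\label{thm:asym}
For each $d\ge3$ there is $c_d>0$ such that every convex body $K\subset\R^d$ satisfies, as $t\to\infty$,
\[
h(tK\cap\Z^d)=(c_d+o(1))\,t^{d\alpha_d}\max_{K'\subseteq K}\Omega(K'),
\]
where $K'$ ranges over convex bodies. If $A_t\subset tK\cap\Z^d$ are non-averaging sets of asymptotically largest size, then every weak limit of $t^{-d\alpha_d}\sum_{a\in A_t}\delta_{a/t}$ is $c_d$ times the affine surface area measure of a maximizing $K'$.
\end{theorem}

Thus $h([n]^d)/n^{d\alpha_d}$ converges for $d\ge3$. By the affine isoperimetric inequality, extremal sets in a ball equidistribute on its boundary. The model for this statement is the theorem of B\'ar\'any and Prodromou \cite{BP} on convex lattice polygons. The constant $c_d$ is defined by a limit in Section \ref{sec:asym}, and we do not know its value. We have not proved an asymptotic formula for $d\le2$. In particular, we do not decide whether $h([n])/n^{1/4}$ converges.

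Here is an outline of the proofs. As in \cite{PZ}, the structure theorem of \cite{CFP} leads to a dichotomy: a non-averaging set either lies near a convex surface or is a projection of a dense set in a higher dimension. We prove the second alternative without logarithmic loss, raising the dimension by exactly one. We then apply the dichotomy over every cube of a dyadic subdivision. When the first alternative holds, we improve an approximate tangent plane at each point and subdivide again. The planes over different cubes remain compatible, so a single bound on total curvature serves all scales, and no constant factor is lost per step. The second alternative brings a branch closer to its end, where a case proved earlier takes over. The whole tree is cheap to describe, and this gives the containers.

For $d\ge3$ the second alternative concerns few points, and the planes become so accurate that distant points cannot enter the same average. Large non-averaging sets can then be cut into patches and reassembled, which gives Theorem \ref{thm:asym}.

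\medskip
\noindent\emph{Structure of the paper.} Section \ref{sec:convex} contains the geometry and Section \ref{sec:lift} the additive input. Theorems \ref{thm:count}--\ref{thm:cont} are proved in Section \ref{sec:box}, and Theorem \ref{thm:asym} in Section \ref{sec:asym}.

\medskip
\noindent\emph{Notations.} Implied constants, and the positive constants $c,C$, may depend on $d$ and on parameters fixed in terms of $d$. We write $\|y\|$ for the distance from $y$ to $\Z$, and $y_-=\max(-y,0)$. The set of subset sums of $X$ is $\Sigma(X)$, and its zonotope is $\mathcal Z(X)=\sum_{x\in X}[0,1]x$. A \emph{copy} of a box is its image under an injective affine map. Note that if an affine map takes $\tilde A$ bijectively onto a non-averaging set, then $\tilde A$ is non-averaging.

\section{Convex geometry lemmas}\label{sec:convex}

Call a finite set $X\subset\R^d$ \emph{$w$-convex} if each $a\in X$ has a unit vector $u_a$ with $u_a\cdot(b-a)\le w$ for all $b\in X$.

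\begin{lemma}\label{lem:convexify}
Let $X\subset[0,1]^d$ be finite, $s\ge1$ and $0<w<1$. If no $a\in X$ has $\mathcal Z(X-a)\supseteq[-s,s]^d$, then $X$ can be made $w$-convex by deleting $O(sw^{-d})$ points.
\end{lemma}

\begin{proof}
By separation, each $a$ has a unit vector $u_a$ with $\sum_b\max(u_a\cdot(b-a),0)\le\sqrt d\,s$. So fewer than $j=\lceil2\sqrt d\,s/w\rceil$ points $b$ have $u_a\cdot(b-a)>w/2$. Take a $w/(4\sqrt d)$-net of the unit sphere of size $O(w^{1-d})$. For each $u$ in the net, delete the $j$ points of $X$ furthest in direction $u$. Suppose that $a,b$ remain and $u_a\cdot(b-a)>w$. Then all $j$ points $b'$ deleted for the net point nearest to $u_a$ have $u_a\cdot(b'-a)>w/2$, a contradiction.
\end{proof}

For the rest of the section let $d\ge2$, $m=d-1$, fix $\beta\in[1/4,1)$, and put $\gamma=(1-\beta)/2$. Write points as $a=(x_a,z_a)\in\R^m\times\R$. A dyadic cube $Q\subseteq[0,1)^m$ has side $r_Q$, volume $|Q|$ and closed concentric triple $3Q$. We write $X_Q$ for the points of $X$ over $Q$. A \emph{slab} of height $H$ over $Q$ is a set $\{x\in\overline Q,\ 0\le z-\ell(x)\le H\}$ with $\ell$ affine.

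Suppose that each $a\in X$ is given a \emph{slope} $\xi_a\in\R^m$. Put
\[
\ell_a(x)=z_a+\xi_a\cdot(x-x_a),\quad e(a,b)=z_b-\ell_a(x_b),\quad
\lambda_Q=1+\frac{\diam\{\xi_a:a\in X_Q\}}{r_Q}.
\]
Since $e(a,b)+e(b,a)=(\xi_b-\xi_a)\cdot(x_b-x_a)$,
\begin{equation}\label{inslab}
e\ge-r_Q^2\text{ on }X_Q\quad\Longrightarrow\quad|e|\ll\lambda_Qr_Q^2\text{ on }X_Q.
\end{equation}
In that case $X_Q$ lies in a slab of height $O(\lambda_Qr_Q^2)$. The next lemma plays the role of the linear approximation lemma of \cite{PZ}, and allows cubes of different sizes.

\begin{lemma}\label{lem:curv}
Let $L\ge1$ and let $\mathcal Q$ be a family of disjoint dyadic cubes.
\begin{enumerate}
\item[(i)] For a convex $L$-Lipschitz function $g$ on $\R^m$, put $\omega_Q=\diam\partial g(3Q)/r_Q$. The cubes of $\mathcal Q$ with $\omega_Q>u$ have total volume $O(L/u)$.
\item[(ii)] Let $X$ lie over $\bigcup\mathcal Q$, with $|\xi_a|\le L$ and $e(a,b)\ge-|x_b-x_a|^2-r_Q^2$ whenever $Q\in\mathcal Q$, $a\in X_Q$, $b\in X$. The cubes of $\mathcal Q$ with $\lambda_Q>u$ have total volume $O(L/u)$.
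\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Laplacian of $g$ is a positive measure $\nu$, of mass $O(L)$ on any ball of bounded radius. Subtract from $g$ a supporting affine function at the centre $x_0$ of $Q$, obtaining $g_0\ge0$. The mean $M(t)$ of $g_0$ on the sphere of radius $t$ about $x_0$ is convex and vanishes at $0$. So for almost every $t$, the divergence theorem gives
\[
M(t)\le tM'(t)\ll t^{2-m}\nu(B(x_0,t)).
\]
By the sub-mean value inequality $g_0\ll M(t)$ on $B(x_0,t/2)$, so its subgradients on $B(x_0,t/4)$ are $O(M(t)/t)$. Hence $\omega_Q\ll\nu(B(x_0,Cr_Q))/|Q|$. Now apply the weak Hardy--Littlewood maximal inequality.

(ii) First note that if an affine function $\ell\le g$ satisfies $\ell(x)\ge g(x)-r_Q^2$ at some $x\in Q$, then
\begin{equation}\label{subgrad}
|\nabla\ell-p|\le(1+\omega_Q)r_Q\qquad\text{for all }p\in\partial g(3Q).
\end{equation}
This follows by comparing the increments of $\ell$ and $g$ from $x$ to $x+r_Qv$ for unit vectors $v$. For $a\in X_Q$ consider $\ell_a(x)-|x-x_a|^2+|x|^2-r_Q^2$, an affine function with gradient $\xi_a+2x_a$. Let $g$ be the maximum of all these functions. It is $O(L)$-Lipschitz, and by hypothesis it exceeds the function of $a$ by at most $r_Q^2$ at $x_a$. Thus $\lambda_Q\ll1+\omega_Q$ by \eqref{subgrad}, and (i) applies.
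\end{proof}

It follows that every subfamily of $\mathcal Q$ of total volume $\rho$ satisfies
\begin{equation}\label{holder}
\sum\lambda_Q^\beta|Q|\ll\int_0^\rho(L/y)^\beta\,dy\ll L^\beta\rho^{2\gamma},
\end{equation}
and likewise with $1+\omega_Q$ in place of $\lambda_Q$. We use this to make approximate tangent planes more accurate.

\begin{lemma}\label{lem:refine}
Let $\tau>0$ be sufficiently small. Let $X$ be a $\tau^{22}$-convex set over $[0,1)^m$, with slopes $|\xi_a|\le1$ such that $e\ge-\tau^{20}$. Suppose that every slab of height $H\ge\tau^{20}$ over a dyadic cube of side $r\ge\tau^{10}$ contains at most $\Phi(H/r^2)^\beta r^m$ points of $X$.

Then one can delete $O(\Phi\tau^{2\gamma})$ points, including all those with $x_a$ within $\tau$ of $\partial[0,1]^m$, and change the other slopes by $O(\tau^3)$, so that $e\ge-O(\tau^{22})$.
\end{lemma}

\begin{proof}
Take dyadic numbers $\rho\in[\tau^5,2\tau^5)$ and $\rho_1\in[\tau^{10},2\tau^{10})$. By \eqref{inslab} and \eqref{holder}, a union of dyadic cubes of side $\rho_1$ with volume $O(\tau)$ carries $O(\Phi\tau^{2\gamma})$ points. For $a\in X$ let $Q$ be the cube of side $\rho$ below it. Delete $a$ if $\lambda_Q>1/\tau$, or if $x_a$ is within $\tau\rho$ of the boundary of the convex hull of $\{x_b:b\in X_Q\}$, or if $x_a$ is within $\tau$ of $\partial[0,1]^m$. Each of these three sets lies over such a union, the first by Lemma \ref{lem:curv}.

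Let $a$ remain, and write $u_a=(p,-\nu)$. For all $b$ in the original set,
\[
(p-\nu\xi_a)\cdot(x_b-x_a)-\nu e(a,b)\le\tau^{22}.
\]
For $b\in X_Q$ we have $|e(a,b)|\ll\rho^2/\tau$, and the convex hull of the vectors $x_b-x_a$ contains the ball of radius $\tau\rho$ about $0$. Hence $|p-\nu\xi_a|\ll\rho/\tau^2\ll\tau^3$. As $u_a$ is a unit vector, $|\nu|\gg1$, and the new slope $p/\nu$ is within $O(\tau^3)$ of $\xi_a$.

If $\nu>0$, the new slope has $e(a,b)\ge-O(\tau^{22})$ for all $b$. If $\nu<0$ for some remaining $a$, its old slope satisfies $-\tau^{20}\le e(a,b)\le O(\tau^3)$ for all $b$. Then $|X|\ll\Phi\tau^{3\beta}\le\Phi\tau^{2\gamma}$, and we delete everything.
\end{proof}

\section{Structure theorem and lifting}\label{sec:lift}

For a convex body $M\subset\R^d$ put $\langle M\rangle=|(M-M)\cap\Z^d|$. Call $M$ \emph{full} if $(M-M)\cap\Z^d$ spans $\R^d$. If $M$ is not full, its lattice points lie in a hyperplane. We use two standard facts without further reference \cite[Chapter 3]{TV}. First, a full body has $\langle M\rangle\ll\vol M$. Second, by the discrete John theorem, a subset of $M\cap\Z^d$ of affine dimension at most $j$ lies in a copy of a $j$-dimensional box with $O(\langle M\rangle)$ points.

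The following is the structure theorem of Conlon, Fox and Pham \cite{CFP}, in the multidimensional form of \cite[Theorem 3]{PZ}. We have enlarged the progression to a symmetric one and decreased $c$ accordingly.

\begin{theorem}\label{thm:CFP}
For all $d$, $K>1$ and $\eta\in(0,1)$ there are $c,C>0$ with the following property. Let $X$ be a sufficiently large subset of a box in $\Z^d$ which contains $0$ and has at most $|X|^K$ points. Let $|X|^\eta\le t\le c|X|/\log|X|$. Then there are $d'\le C$, a homomorphism $\phi:\Z^{d'}\to\Z^d$, a set $R=\prod_{i\le d'}[-w_i,w_i]$ with positive integers $w_i$, and sets $X'\subseteq\hat X\subseteq X$ such that
\[
|X'|\le t,\qquad|X\setminus\hat X|\le Ct\log|X|,\qquad\hat X\subseteq\phi(R\cap\Z^{d'}).
\]
Moreover $\phi$ is injective on $ctR\cap\Z^{d'}$, and $\Sigma(X')$ contains a translate of $\phi(ctR\cap\Z^{d'})$.
\end{theorem}

Passing from such a progression to the lattice points of a zonotope is an idea from \cite{CFP,PZ}; see also \cite{CHMZ}. We combine it with Khinchin's flatness theorem \cite{KL}: a compact convex set without lattice points has bounded width with respect to some nonzero integer linear form.

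\begin{lemma}\label{lem:lift}
For all $d,K$ there is $C$ such that the following holds. Let $M\subset\R^d$ be a convex body symmetric about $0$, let $s\ge C$, and suppose that $|M\cap\Z^d|\le s^K$. Let $X\subset M\cap\Z^d$ have no nonempty subset with sum zero, and suppose that $\mathcal Z(X)\supseteq sM$. Then there is a real linear form $\theta$ such that $\|\theta(x)\|\le C/s$ for all but at most $s$ points $x\in X$, and the body
\[
\tilde M=\{(x,y)\in M\times\R:|y-\theta(x)|\le C/s\}\subset\R^{d+1}
\]
is full. In particular $\langle\tilde M\rangle\ll\vol(M)/s$.
\end{lemma}

\begin{proof}
Put $t=\lfloor\sqrt s\rfloor$. For $Y\subseteq X$ let $f(Y)$ be the number of sums of at most $t$ distinct elements of $Y$. Then $1\le f(Y)\le|tM\cap\Z^d|\le t^{J/2}$ for some $J=J(d,K)$. Put $u=s/(4J+4)$. As long as deleting at most $u$ points divides $f$ by more than $\sqrt t$, do so. After at most $J$ rounds we reach a set $X_0$ for which this is impossible.

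Since $\mathcal Z(X)\subseteq|X|M$, we have $s/2\le|X_0|\le s^K$. By the discrete John theorem we may apply Theorem \ref{thm:CFP} to $X_0$. It gives
\begin{equation}\label{flarge}
f(X_0)\ge|\Sigma(X')|\gg|tR\cap\Z^{d'}|.
\end{equation}
Choose a preimage $\tilde x\in R\cap\Z^{d'}$ of each $x\in\hat X$. Fix $x_0\in\hat X\setminus X'$ and put $X_1=\hat X\setminus(X'\cup\{x_0\})$. Choose $q\in\Z^{d'}$ with $\phi(q+(ctR\cap\Z^{d'}))\subseteq x_0+\Sigma(X')$, so that $\phi(q)\in(t+1)M$. Extend $\phi$ linearly and let
\[
Z=q+\sum_{x\in X_1}[0,1]\tilde x.
\]
Every point of $Z$ has a representation with at most $d'$ non-integer coefficients. So a lattice point of $Z$ is a subset sum of the $\tilde x$ plus a point of $q+(d'R\cap\Z^{d'})$. Its image under $\phi$ is the sum of a nonempty subset of $X$, and is therefore nonzero. On the other hand, comparing support functions gives
\[
\phi(Z)\supseteq(s-|X\setminus X_1|-t-1)M\supseteq(s/2)M.
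\]
Thus $Z\cap\ker\phi$ is nonempty and has no lattice point. In particular $\ker\phi\ne0$. By the flatness theorem, some nonzero integer form on $\ker\phi\cap\Z^{d'}$ varies by $O(1)$ on $Z\cap\ker\phi$. This sublattice is primitive, so the form extends to $\psi:\Z^{d'}\to\Z$. The linear map $(\phi,\psi)$ is onto $\R^{d+1}$.

The convex set $Z'=(\phi,\psi)(Z)$ has a fibre of length $O(1)$ over $0$, an interior point of $\phi(Z)$. Supporting hyperplanes at the ends of this fibre give linear forms $\theta,\theta'$ and a number $y_0$ with
\[
0\le y-y_0-\theta(x)\le O(1)+(\theta'-\theta)(x)\qquad\text{for }(x,y)\in Z'.
\]
Taking $x\in(s/2)M$ shows that $|\theta'-\theta|\ll1/s$ on $M$. Hence $y-\theta(x)$ varies by $O(1)$ on the part of $Z'$ over $2sM$. It follows that any $s$ or fewer of the numbers $\psi(\tilde x)-\theta(x)$, $x\in X_1$, have sum $O(1)$. If $C$ is large, at most $u/4$ of them exceed $C/s$, and at most $u/4$ are below $-C/s$. Let $X_2$ consist of the other points of $X_1$. Then $|X_0\setminus X_2|\le u$, so $|X\setminus X_2|\le s$, and $(x,\psi(\tilde x))\in\tilde M\cap\Z^{d+1}$ for $x\in X_2$.

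If $\tilde M$ were not full, the points $\tilde x$ with $x\in X_2$ would lie in a proper subspace. Such a subspace contains at most a $1/t$ fraction of $tR\cap\Z^{d'}$. By \eqref{flarge} we would get $f(X_2)\ll f(X_0)/t$, contrary to the choice of $X_0$.
\end{proof}

A \emph{Bohr subset} is a subset defined by a condition $\|\theta(x)+\theta_0\|\le\rho$. A box with $V\ge2$ points has $V^{O(1)}$ Bohr subsets. Indeed, the coefficients can be taken in $[0,1]$, and the subset is then determined by a face of an arrangement of $V^{O(1)}$ hyperplanes in the space of $(\theta,\theta_0,\rho)$. In the same way, a bounded number of half-spaces cut out $V^{O(1)}$ subsets.

\section{Non-averaging sets in boxes}\label{sec:box}

\subsection{Reduction}

Weights pass to subsets and affine images, and add under unions. Every $Y$ has weight $|Y|$. A constant factor in a weight can be absorbed into the exponent. All exponents below depend only on $d$.

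\begin{prop}\label{prop:main}
The box $B=[n_1]\times\dots\times[n_d]$, with sides in any order, has weight $W$ in each of the following cases:
\begin{enumerate}
\item[(a)] $d\ge2$ and $W=|B|^{\alpha_d}$;
\item[(b)] $d\le3$ and $W=n_1^{1/4}(n_2\cdots n_d)^{3/4}$.
\end{enumerate}
\end{prop}

Theorem \ref{thm:cont} follows by fixing all but the first $j$ coordinates and adding up the weights of the slices. We use (a) for $2\le j\le d$, and (b) for $j=\min(d,3)$.

Next, a set $Y$ of weight $W\ge1$ has $\log\mathcal N(Y)\ll W$. Given a non-averaging $A\subseteq Y$, choose containers $C_j$ for $\delta=2^{-j}$, $j=1,2,\dots$, until $2^{-j}W<1$. The last one contains $A$, and there are at most $e^W$ such sequences. The set $A$ is the union of $A\cap C_1$ and the sets $(A\cap C_{j+1})\setminus C_j$. The first has $2^{O(W)}$ possible values. The $j$-th of the others has at most $2^{-j}W$ points, chosen from $2^{O(j)}W$, so it has $\exp(O(j2^{-j}W))$ possible values. Multiplying these counts proves the assertion, and with it the upper bounds of Theorems \ref{thm:count} and \ref{thm:box}.

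We prove Proposition \ref{prop:main} in this order: (a) for $d\ge3$, (a) for $d=2$, and (b) for $d=1,2,3$. Fix one of these cases and an integer $N$. Let $\Delta\in[1,N]$ be the least number such that $|A|\le\Delta W$ for every $d$-dimensional box and every non-averaging subset $A$ of it with $|A|\le N$.

\begin{claim}\label{claim}
There are $c,C>0$, independent of $N$, such that for every $B$ and $T\ge C$ there is a family of at most $\exp(T^{-c}W)$ sets of size at most $T^CW$ with the following property. Every non-averaging $A\subseteq B$ with $|A|\le N$ has all but at most $T^{-c}\Delta W$ of its points in one of these sets.
\end{claim}

Taking $T$ to be a large constant gives $\Delta\le T^C+\Delta/2$. So $\Delta=O(1)$ uniformly in $N$, and the claim then gives the proposition.

\begin{proof}[Proof of Claim \ref{claim} for $d=1$]
Write $n=W^4$. If $W\le T^2$, use the container $[n]$. Otherwise put $s=W/T$. Suppose that $\mathcal Z(A-a)\supseteq[-sn,sn]$ for some $a\in A$. By Lemma \ref{lem:lift}, all but $s$ points of $A$ lie in a Bohr subset of $[n]$ which is covered by an affine image of a planar box with $O(TW^3)$ points. By (a), this subset has weight $O(T^{1/3}W)$. Take the containers with $\delta=1/T$ of each of the $n^{O(1)}$ subsets that arise.

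If there is no such $a$, apply Lemma \ref{lem:convexify} with $w=T^{-1/2}$. All but $O(wW)$ points lie in two intervals of length $wn$, so $|A|\ll w^{1/4}\Delta W$, and the empty container suffices.
\end{proof}

\subsection{The subdivision}\label{sec:tree}

Let $d\ge2$. Put $\beta=\alpha_d$ in case (a) and $\beta=1/4$ in case (b). In case (b) we may assume that $n_2\ge n_d$, and also that $n_1\ge n_2n_d$, since otherwise (a) is stronger. Rescale $B$ into $[0,1)^d$, taking the first coordinate as the vertical one. Fullness and $\langle\cdot\rangle$ now refer to the lattice $\prod n_i^{-1}\Z$, and $v(\cdot)=|B|\vol(\cdot)$ is the volume relative to this lattice.

A slab $S$ of height $H$ over a cube of side $r$ satisfies
\begin{equation}\label{slab}
|A\cap S|\ll\Delta W(H/r^2)^\beta r^m,
\end{equation}
provided that $S$ is full in case (a), and that $rn_d\ge1$ and $Hn_d\ge r$ in case (b). In case (a) the right side is just $\Delta v(S)^\beta$. In case (b) we have $Hn_1\ge rn_2$, so an integer shear puts the lattice points of $S$ in a box with sides $O(Hn_1),O(rn_2),\dots,O(rn_d)$. Then \eqref{slab} follows because $m\le2$. Such a slab is also full.

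For a dyadic cube $Q$ of side $r$, put $k=W|Q|$ and $P=r^mn_2\cdots n_d$. A slab $S$ of height $\lambda r^2$ over $Q$ has
\begin{equation}\label{volume}
v(S)=\lambda k^{1/\beta}\ \text{ in case (a)},\qquad v(S)\le\lambda k^4/P^2\ \text{ in case (b)}.
\end{equation}

Fix a sufficiently small $\eps=\eps(d)>0$. Below, $c_0>0$ and the constants in $O(\eps)$ do not depend on $\eps$. Put $\tau_0=T^{-\eps}$ and $L=\tau_0^{-\gamma^2}$.

We visit dyadic cubes, starting from the root $[0,1)^m$ and deleting points as we go. The current set is always called $A$, and cubes with $A_Q=\emptyset$ are ignored. Each cube carries a number $\sigma$, which starts at $1$ and is inherited by children. The current value of $\sigma$ defines
\[
\kappa=\begin{cases}k/\sigma&\text{in case (a)},\\ \min(k/\sigma,\ rn_d)&\text{in case (b)},\end{cases}
\qquad\tau=\kappa^{-\eps},\qquad s=k\tau^{23d}.
\]
At a cube $Q$ we do the following.

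\smallskip
\noindent\textbf{Step 0.} At the root, let $S_Q=[0,1]^d$ and $\lambda=1$. At other cubes the points will have slopes. Let $\lambda=\lambda_Q$, and let $S_Q\supseteq A_Q$ be the slab $|z-\ell_a(x)|\le C\lambda r^2$ given by \eqref{inslab}, for some $a\in A_Q$. If $S_Q$ is not full, delete $A_Q$.

\smallskip
\noindent\textbf{Step 1.} While $\kappa>T$ and some $a\in A_Q$ has $\mathcal Z(A_Q-a)\supseteq s(S_Q-S_Q)$, perform a \emph{lift}. That is, apply Lemma \ref{lem:lift} to $(A_Q-a)\setminus\{0\}$ and $M=S_Q-S_Q$, mark the at most $s$ exceptional points, and replace $\sigma$ by $s$. Marked points are deleted only at the very end.

\smallskip
\noindent\textbf{Step 2.} If $\kappa\le T$ or $\lambda>\tau^{-\gamma}$, call $Q$ a \emph{leaf} and stop there.

\smallskip
\noindent\textbf{Step 3.} Otherwise, map $S_Q$ onto $[0,1]^d$ by a vertical shear and a rescaling. By Lemma \ref{lem:convexify}, deleting $O(k\tau^d)$ points makes the image of $A_Q$ a $\tau^{22}$-convex set. If $Q$ is not the root, apply Lemma \ref{lem:refine} to it. Then visit the children of $Q$.

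\smallskip
At the root, Step 3 creates the slopes instead. In case (a), split $A$ into $2d$ classes according to the largest coordinate of $u_a$ in absolute value and its sign. Treat the classes separately from then on, taking that coordinate as the vertical one.

In case (b), write $u_a=(p,-\nu)$. If $|\nu|<1/L$, then $x_a$ is within $O(1/L)$ of the boundary of the convex hull of the projection of $A$. Such points lie over $O(L^{m-1})$ cubes of side $1/L\ge1/n_d$. Their number is therefore $O(\Delta WL^{m-1-3m/4})=O(\Delta WL^{-1/2})$. Delete them, and split the rest into two classes by the sign of $\nu$.

In both cases, after a reflection if necessary, the slopes $\xi_a=p/\nu$ satisfy $|\xi_a|\le L$ and $e\ge-L\tau^{22}\ge-\tau^{21}$ within each class.

\medskip
\noindent\emph{The steps are legitimate.} Each lift, and each passage to a child, at least halves $\kappa$. Lifts and Step 3 occur only when $\tau<\tau_0$. So along any branch, the sum of $\tau^c$ over these operations is $O(\tau_0^c)$ for each fixed $c>0$.

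We maintain two inequalities on arrival at a cube $Q$ other than the root. For $a\in A_Q$ and $b$ in the same class,
\begin{equation}\label{inv}
\begin{aligned}
e(a,b)&\ge-\tau^{20}r^2&&\text{if }b\in A_Q,\\
e(a,b)&\ge-\tau^{20}r^2-\zeta_Q|x_b-x_a|^2&&\text{in general},
\end{aligned}
\end{equation}
where $\zeta_Q=0$ for the children of the root. In the original scale, Step 3 changes slopes by $O(\lambda\tau^3r)=O(\tau^{5/2}r)$. It leaves $e\ge-O(\lambda\tau^{22}r^2)\ge-\tau^{20}r^2/4$ on $A_Q$. If $b$ is not over $Q$, then $|x_b-x_a|\ge\tau r$ for each remaining $a\in A_Q$, and so $e(a,b)\ge-(\zeta_Q+\tau)|x_b-x_a|^2$. Thus \eqref{inv} holds for the children with $\zeta_Q+\tau$. For large $T$ we always have $\zeta_Q\le1$ and $|\xi_a|\le L+1$.

A visited cube other than the root has $k\ge2^{-m}T$. Its value of $\lambda$ is $O(L)$ or at most three times that of its parent, so $\lambda\ll k^\eps$. In Step 1 we have $s\ge k^{1-23d\eps}$, so Lemma \ref{lem:lift} applies with $K=10$ by \eqref{volume}.

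In case (a), if $S_Q$ is full, then \eqref{PZ} in dimension $d-1$ shows that every hyperplane $\Pi$ satisfies
\begin{equation}\label{flat}
|A_Q\cap\Pi|\ll k^{\alpha_{d-1}/\alpha_d+O(\eps)}\le k^{1-c_0}.
\end{equation}
Now the slab hypothesis of Lemma \ref{lem:refine} holds with $\Phi\ll\Delta\lambda^\beta k$. In case (a), use \eqref{slab} for full slabs, and \eqref{flat} with $\tau\ge k^{-\eps}$ for the others. In case (b), \eqref{slab} always applies because $rn_d\ge\tau^{-1/\eps}$.

\medskip
\noindent\emph{Few points are lost.} Each lift and each use of Step 3 away from the root costs $O(\Delta k\tau^\gamma)$ points. Summing along branches gives a total of $O(\Delta W\tau_0^\gamma)$. Step 0 deletes points only in case (a), and then $O(k^{1-c_0})$ of them, by \eqref{flat} for the parent. Such cubes are disjoint, so the total is $O(WT^{-c_0})$.

If the root is not a leaf, then by \eqref{inv} Lemma \ref{lem:curv}(ii) applies to the leaves of each class. The leaves with $\lambda>\tau_0^{-\gamma}$ have total volume $O(L\tau_0^\gamma)$. By \eqref{holder} and \eqref{slab} they carry
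\[
O(\Delta WL\tau_0^{2\gamma^2})=O(\Delta W\tau_0^{\gamma^2})
\]
points. Delete these points and all marked points. We have lost $O(T^{-c}\Delta W)$ points altogether, and every remaining leaf has $\kappa\le T$ and $\lambda\le T$.

\subsection{The leaves}

Let $Y'_Q$ be the set of lattice points lying in the slabs of $Q$ and of all its ancestors. For a leaf $Q$ with $\sigma=1$, put $Y_Q=Y'_Q$. Otherwise let the latest lift on its branch have been made at $Q_0\supseteq Q$, with centre $a$ and form $\theta$, and put
\[
Y_Q=\{b\in Y'_Q:\|\theta(b-a)\|\le C/\sigma\}.
\]
In both cases $A_Q\subseteq Y_Q$.

\begin{lemma}\label{lem:leaf}
For each remaining leaf, either $Y_Q$ has weight $T^{O(1)}k$, or else $k\gg T$ and $|A_Q|\ll k^{1-c_0}$.
\end{lemma}

\begin{proof}
Suppose first that we are in case (b) and $rn_d\le T$. Shear as in the proof of \eqref{slab} and fix the $d$-th coordinate. This gives $O(T)$ slices, each of weight $O(\lambda^{1/4}k)$ by (b) in dimension $d-1$.

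Otherwise $k\le T\sigma$. If $\sigma=1$, then $|Y_Q|\le T^{O(1)}$ by \eqref{volume}. So let $\sigma>1$, and let $\tilde M$ be the body from the latest lift. With $k_0=W|Q_0|$ we have
\[
k_0^{1-23d\eps}\le\sigma\le k\le k_0.
\]
If $Q\ne Q_0$, the middle inequality holds because the parent of $Q$ was not a leaf. The set $A_Q-a$ lifts to a non-averaging set $\tilde A$ of lattice points of $\tilde M$. It also lies in
\[
\tilde S=\{(b-a,y):b\in S_Q,\ |y-\theta(b-a)|\le C/\sigma\},
\]
whose lattice points project onto a superset of $Y_Q-a$. Relative to the lattice, $\tilde S$ has volume $O(v(S_Q)/\sigma)$.

\smallskip
\noindent\emph{Case (a), $d\ge3$.} Here $\langle\tilde M\rangle\ll k^{2/(d-1)+O(\eps)}$ and $2\alpha_{d+1}/(d-1)\le3/5$. So \eqref{PZ} gives
\begin{equation}\label{nolift}
|\tilde A|\ll k^{2/3}.
\end{equation}

\noindent\emph{Case (a), $d=2$.} If $\tilde S$ is full, then (a) in dimension three gives $Y_Q$ the weight $O((\lambda k^3/\sigma)^{1/2})=O(Tk)$. Otherwise $\tilde A$ is planar. As $\langle\tilde M\rangle\ll k^{2+O(\eps)}$, \eqref{PZ} gives $|\tilde A|\ll k^{3/4}$.

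\smallskip
\noindent\emph{Case (b).} Here $\langle\tilde M\rangle\ll k^{3+O(\eps)}/P^2$. The slab $S_Q$ meets $O(P)$ vertical lattice lines. Over each of them, $\tilde S$ is a translate of one parallelogram, of area $O(\lambda k^4/(P^3\sigma))$ relative to the planar lattice. If this parallelogram is full, then (a) in dimension two gives $Y_Q$ the weight $O((\lambda k^4/\sigma)^{1/3})=O(Tk)$.

Suppose that it is not full. If $P\ge k^{3/4}$, then \eqref{PZ} in dimension $d+1\le4$ gives $|\tilde A|\ll k^{9/10+O(\eps)}$. If $P<k^{3/4}$, let $F$ be the section of $\tilde M$ by the plane of the vertical axis and the new axis. The points of $\tilde A$ over one line are collinear and have differences in $F-F$. So they lie in a progression of length $O(\langle F\rangle)$. If $P'\ll P$ lines are occupied, then $3\tilde M$ has at least $P'\langle F\rangle$ lattice points, so $P'\langle F\rangle\ll\langle\tilde M\rangle$. By \eqref{PZ} in dimension one,
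\[
|\tilde A|\ll P'\langle F\rangle^{1/4+\eps}\ll P^{3/4}(k^3/P^2)^{1/4}k^{O(\eps)}\le k^{15/16+O(\eps)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{claim} for $d\ge2$]
We may assume $W>T$, since otherwise $B$ is a suitable container. Delete the points over leaves of the second kind in Lemma \ref{lem:leaf}, at a cost of $O(WT^{-c_0})$. What is left of $A$ lies in the union $Y$ of the sets $Y_Q$ over the other leaves of all classes. This union has weight $T^{C_1}W$ for a constant $C_1$.

To determine $Y$, record for each class and each visited cube $Q$ whether it was subdivided, kept or discarded. Record also the set $Y'_Q$ and, if a lift was made at $Q$, the Bohr subset of $Y'_Q$ given by the last such lift. The set $Y'$ of the parent lies in a copy of a box with $k^{O(1)}$ points. So given the parent's record, there are $k^{O(1)}$ possibilities for the record of $Q$.

Each level has $W/k$ cubes, and only levels with $k\ge2^{-m}T$ occur. Hence there are $\exp(O(WT^{-1}\log T))$ possible sets $Y$. Taking the containers of each, with $\delta=T^{-C_1-1}$, proves the claim.
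\end{proof}

\subsection{Constructions}

To finish Theorem \ref{thm:box} we show that $h(B)\gg|B|/D$, where $D=D(B)$. It is enough to work in a box whose sides are larger by a constant factor, since such a box splits into $O(1)$ translates of $B$.

\smallskip
\noindent\textbf{Case 1: $D\ge n_1$.} We may assume $d\ge2$. We use a randomly translated lattice, in the spirit of B\'ar\'any and Matou\v sek \cite{BM}. Let $\Gamma=\prod n_i^{-1}\Z$ and $\eta=c/D$ with $c$ small. Call a point $x$ of the shell $1-\eta\le|x|\le1$ \emph{bad} if some nonzero $u\in\Gamma$ has $|x+u|\le1$ and $u\cdot x\ge0$. Such a $u$ can be taken primitive, and it satisfies $|u|^2+2u\cdot x\le2\eta$. A given $u$ therefore spoils a fraction $O(\eta/|u|)$ of the shell.

Apart from the two on the first axis, there are $O(\sum_{j=2}^dy^jn_1\cdots n_j)$ primitive vectors of length at most $y$. Summing over dyadic $y\ll\sqrt\eta$, the bad fraction is
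\[
\ll\sum_{j=1}^d\eta^{(j+1)/2}n_1\cdots n_j\ll c.
\]
So some translate of $\Gamma$ has $\gg|B|/D$ points in the shell which are not bad. Each such $x$ is the unique maximizer of $b\mapsto x\cdot b$ among them, so they form a non-averaging set.

\smallskip
\noindent\textbf{Case 2: $D<n_1$.} We put a projected parabola, as in \cite{Bosz}, in every column. Add sides of length one so that $d\ge3$. Put
\[
q=\lfloor n_1/D\rfloor,\quad U=\max(n_2,qn_3),\quad w=qn_2/U\ge1,\quad M=\lceil Cwq^2\rceil,
\]
and $F(x)=\sum_{i\ge2}\lceil U^2/n_i^2\rceil x_i^2$. Consider the $\gg|B|/D$ points
\[
p(x,y)=\big(M(F(x)+y^2)+y,\ x\big),\qquad x\in[n_2]\times\dots\times[n_d],\quad y\in[q].
\]
Their first coordinates are $O(MU^2)=O(q^3n_2^2+q^4n_2n_3)$. This is $O(n_1)$, because $D\ge(n_1n_2)^{2/3}$ and $D\ge(n_1^3n_2n_3)^{1/4}$.

Suppose that $p(x_0,y_0)$ is the mean of $j$ other points. Summing over them,
\[
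M\sum\big(F(x-x_0)+y^2-y_0^2\big)=-\sum(y-y_0).
\]
Hence $\sum F(x-x_0)\le2jq^2$, so at least half of the points have $F(x-x_0)\le4q^2$. This restricts the $i$-th coordinate of $x-x_0$ to size at most $2qn_i/U$, which leaves $O(w)$ values of $x$. Thus $j\ll wq$, and $|\sum(y-y_0)|<M$ if $C$ is large. Being a multiple of $M$, this sum vanishes. But then $\sum(F(x-x_0)+(y-y_0)^2)=0$, which is impossible. This completes the proofs of Theorems \ref{thm:count} and \ref{thm:box}. \qed

\section{Non-averaging sets in convex bodies}\label{sec:asym}

Throughout this section $d\ge3$, $m=d-1$, $\beta=\alpha_d$, $t\to\infty$ and $W=t^{d\beta}$. By Proposition \ref{prop:main}, every full convex body $M$ satisfies
\begin{equation}\label{sharp}
h(M\cap\Z^d)\ll(\vol M)^\beta.
\end{equation}

\subsection{Accurate tangent planes}

\begin{prop}\label{prop:sep}
Fix a lattice $\Gamma\subset\R^d$ and $c>0$. Let $A$ be a non-averaging subset of a translate of $t^{-1}\Gamma$, lying over $[0,1)^m$, with bounded slopes such that $e\ge-W^{-c}$. After deleting $o(W)$ points and changing the slopes by $o(1)$, we have $\max_a\sum_be(a,b)_-=o(1)$.
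\end{prop}

\begin{proof}
We use the steps of Section \ref{sec:tree} in case (a), whose analysis applies to any lattice. Take $\eps\le c/20$, and treat the root like any other cube. Now $\Delta=O(1)$, and we keep $\sigma=1$, so that $\tau=k^{-\eps}$. We handle all cubes of side $r$ together, for $r=1,1/2,\dots$, until $k\le W^{1/(2d)}$. On arrival at level $r$ we require that $e\ge-\tau^{20}r^2$ everywhere, and that $e(a,b)\ge0$ unless $a,b$ lie over a common dyadic cube of side $2r$. For $r=1$ the second condition is empty.

First delete $A_Q$ if $S_Q$ is not full, or $\lambda_Q>\tau^{-\gamma}$, or Step 1 would make a lift. In the last case $|A_Q|\ll s+k^{2/3}$ by the argument for \eqref{nolift}. With \eqref{flat}, Lemma \ref{lem:curv} and \eqref{holder}, this shows that $O(W\tau^{c'})$ points are deleted, for a constant $c'>0$.

Next we remove the points at which the set is too flat. Let $g=\max_a\ell_a$, so that $z_a\le g(x_a)\le z_a+\tau^{20}r^2$. Put $H=\tau^3r^2$ and $R=\tau^{-1/(4m)}$. For $a\in A_Q$ let
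\[
D_a=\{x\in3Q:g(x)\le\ell_a(x)+H\}.
\]
Let $E_a$ be the John ellipsoid of $D_a$, shrunk by a factor two about its centre.

Fix $Q$ and $u\ge H^{m/2}$, and consider the points $a\in A_Q$ with $u\le\vol D_a<2u$. Suppose that two of them have $x\in E_a\cap E_{a'}$. The affine function $\ell_a-\ell_{a'}$ is at least $-H$ on $D_a$ and at most $H$ at $x$, so it is $O(H)$ on $D_a$. Hence $a$ lies in
\[
\{(y,z):y\in3Q,\ g(y)\le\ell_{a'}(y)+CH,\ |z-\ell_{a'}(y)|\le CH\}.
\]
By convexity of $g$, this convex set has volume $O(Hu)$. By \eqref{sharp} and \eqref{flat}, each $x$ therefore belongs to $O(W(Hu)^\beta)$ of the sets $E_a$. Integrating over $x\in3Q$, the number of points considered is
\[
O\big(k(Hu)^\beta/u\big)=O\big(k(H^{m/2}/u)^{2\gamma}\big).
\]
So only $O(WR^{-2\gamma})$ points have $\vol D_a>RH^{m/2}$. Delete them.

Take a dyadic side length in $[\sqrt H,2\sqrt H)$, and delete the points over cubes $Q'$ of this side with $\omega_{Q'}>R$. By Lemma \ref{lem:curv} and \eqref{holder}, there are again $O(WR^{-2\gamma})$ of them. For each remaining $a$, \eqref{subgrad} shows that $D_a$ contains a ball of radius $\gg\sqrt H/R$ about $x_a$. Comparing with its volume, $\diam D_a\ll R^m\sqrt H=\tau^{5/4}r$. Thus $g-\ell_a>H$ at distance $\tau r$ from $x_a$, and convexity gives
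\[
e(a,b)\ge\tfrac13\tau^2r\,|x_b-x_a|\qquad\text{whenever }|x_b-x_a|\ge\tau r.
\]

Now perform Step 3. It changes slopes by $O(\tau^{5/2}r)$, and leaves points over different cubes at horizontal distance at least $\tau r$. So $e\ge0$ for such pairs, and our requirements hold at level $r/2$.

The losses and the changes of slope are bounded by geometric series, with sums $o(W)$ and $o(1)$. At the last level, $\sum_be(a,b)_-$ has $O(k^2)$ nonzero terms, each at most $r^2=(k/W)^{2/m}$. As $k\le W^{1/(2d)}$, the sum is $o(1)$.
\end{proof}

\subsection{Patches}

For $0<\eta\le1$, an \emph{$\eta$-patch} is a non-averaging set $P$ with slopes such that every $a\in P$ satisfies
\[
x_a\in(-\eta,1+\eta)^m,\quad\big|z_a-\tfrac12|x_a|^2\big|<\eta,\quad|\xi_a-x_a|<\eta,\quad\sum_{b\in P}e(a,b)_-<\eta.
\]
For a lattice $\Lambda$ of covolume one and $v>0$, put
\[
F_{\eta,v}(\Lambda)=\min\big(C_0,\ v^\beta\max|P|\big),
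\]
where $P$ ranges over $\eta$-patches in translates of $v^{1/d}\Lambda$. By \eqref{sharp}, we can choose $C_0=C_0(d)$ so that for each $\Lambda$ the truncation has no effect once $v$ is small. The conditions on a patch are open, so $F_{\eta,v}$ is lower semicontinuous. Moreover $F_{\eta,v}(\Lambda)\le F_{2\eta,v}(g\Lambda)$ for all $g$ in a neighbourhood of the identity of $\mathrm{SL}_d(\R)$ which depends only on $\eta$. Using the invariant probability measure on the space of such lattices, define
\[
c_d=\lim_{\eta\to0}\limsup_{v\to0}\int F_{\eta,v}(\Lambda)\,d\Lambda.
\]

A \emph{chart} of a convex body $K'$ is a small rectangular region, in orthonormal coordinates, near which $K'$ is the epigraph of a Lipschitz convex function $f$. By Alexandrov's theorem \cite{Sch}, almost every $x$ satisfies $\partial f(y)=\nabla f(x)+G_x(y-x)+o(|y-x|)$, where $G_x=D^2f(x)$. For a positive definite $G$ and $\rho>0$, put $\rho'=\rho(\det G)^{1/(2d+2)}$ and
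\[
T_{x,\rho}(y,z)=\Big(\frac{G^{1/2}(y-x)}{\rho'},\ \frac{z-f(x)-\nabla f(x)\cdot(y-x)}{\rho'^2}\Big).
\]
If $G=G_x$, the image of the graph of $f$ tends to the paraboloid $z=|y|^2/2$ as $\rho\to0$, and so do its slopes. The preimage of $[0,1]^m$ has volume $\rho^m(\det G)^{-1/(d+1)}$. The map sends $t^{-1}\Z^d$ to a translate of $v^{1/d}\Lambda_{x,\rho}$, where $\Lambda_{x,\rho}$ has covolume one and does not depend on $t$, and
\[
v=t^{-d}\rho^{-(d+1)},\qquad v^\beta W=\rho^{-m}.
\]

We use the equidistribution of expanding horospheres \cite[Theorem 1.1]{KM}, which Marklof and Str\"ombergsson \cite{MS} applied to other local lattice problems. It says that if $\xi\in\R^m$ is random with a density, then the image of a fixed lattice of covolume one under
\[
(y,z)\mapsto\big(\rho^{1/d}y,\ \rho^{-m/d}(z-\xi\cdot y)\big)
\]
equidistributes as $\rho\to0$.

Let $x$ be uniform in a set of positive measure on which $G_x$ is positive definite. By the area formula, $\nabla f(x)$ has a density. The lattice $\Lambda_{x,\rho}$ is the above image, with $\xi=\nabla f(x)$, multiplied by a matrix of $\mathrm{SL}_d(\R)$ depending only on $G$. So $\Lambda_{x,\rho}$ equidistributes when $G$ is constant. Approximating $G_x$ by simple functions gives the same for $G=G_x$.

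\subsection{The upper bound}

Let $A\subset K\cap t^{-1}\Z^d$ be non-averaging, and suppose that $W^{-1}\sum_{a\in A}\delta_a\to\mu\ne0$ along a sequence of $t$. Let $K'\subseteq K$ be the convex hull of the support of $\mu$.

\begin{lemma}\label{lem:upper}
The set $K'$ is a convex body, and $\mu$ is at most $c_d$ times its affine surface area measure.
\end{lemma}

\begin{proof}
By \eqref{sharp}, $\mu(M)\ll(\vol M)^\beta$ for every convex body $M$, so $K'$ has interior. Enclose $K$ in a cube. A lift for this cube, with $s=W^{1-23d\eps}$, would force $|A|=o(W)$ as in \eqref{nolift}. So by Lemma \ref{lem:convexify}, deleting $o(W)$ points makes $A$ a $W^{-c}$-convex set. Deleting $o(W)$ more, we may assume that $A$ lies within $o(1)$ of the support of $\mu$. Every limit of pairs $(a,u_a)$ then consists of a point of $\partial K'$ and an outer normal there. In particular $\mu$ is supported on $\partial K'$.

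Work in a chart, with constants now allowed to depend on it. The vectors $u_a$ define bounded slopes, so after a fixed dilation Proposition \ref{prop:sep} applies. Every limit $(x,z,\xi)$ of the resulting triples $(x_a,z_a,\xi_a)$ has $z=f(x)$ and $\xi\in\partial f(x)$.

Over a dyadic cube $Q$, the graph of $f$ lies in a slab of height $O((1+\omega_Q)r_Q^2)$, and so has mass $O((1+\omega_Q)^\beta|Q|)$. By \eqref{holder}, the mass over an open set of volume $\rho$ is $O(\rho^{2\gamma})$. Hence the projection of $\mu$ has a density $p$.

Suppose that $G_x$ has a null direction. Fix $j$, and cut a cube of side $\rho\to0$ about $x$ into $j^{m-1}$ rods of width $\rho/j$ parallel to that direction. The graph over each rod lies in a convex set of volume $O(\rho^{m+2}j^{-m-1})$. The total mass is thus $O(\rho^mj^{-2/(m+2)})$. As $j$ is arbitrary, $p=0$ almost everywhere on $\{\det G_x=0\}$.

Now let $x$ be a Lebesgue point of $p$ with $G=G_x$ positive definite. If $\rho$ is small and then $t$ is large, the points of $T_{x,\rho}(A)$ over $[0,1]^m$ that come from the chart form an $\eta$-patch. Hence
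\[
p(x)(\det G_x)^{-1/(d+1)}\le\liminf_{\rho\to0}\liminf_{t\to\infty}F_{\eta,v}(\Lambda_{x,\rho}).
\]
Convolve $F_{2\eta,v}$ with a fixed smooth probability density supported near the identity of $\mathrm{SL}_d(\R)$. The resulting functions dominate $F_{\eta,v}$, have the same integrals as $F_{2\eta,v}$, and form a bounded equicontinuous family. Equidistribution is uniform over such a family. By Fatou's lemma, the average of the left side over any set of such $x$ of positive measure is at most $\limsup_{v\to0}\int F_{2\eta,v}$. Letting $\eta\to0$ gives $p(x)\le c_d(\det G_x)^{1/(d+1)}$ almost everywhere.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
For every convex body $K'\subseteq K$, we have $h(tK\cap\Z^d)\ge(c_d\Omega(K')-o(1))W$.
\end{lemma}

\begin{proof}
Shrinking $K'$ slightly, assume that it lies in the interior of $K$. Fix a small $\vartheta>0$. By the theorems of Lusin and Egorov, we can choose finitely many disjoint compact pieces of $\partial K'$, each inside a chart, which carry all but $\vartheta$ of $\Omega(K')$. We require that on each piece $G_x$ is continuous and positive definite, and the second order expansion of $f$ is uniform. Implied constants may depend on these pieces.

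Let $\eta$ be much smaller. Subdivide the pieces into disjoint compact pieces, losing at most $\vartheta$ more, so that on each of them $G_x$ is within $\eta$ of one of its values $G$. Use this $G$ in $T_{x,\rho}$. For small $\rho$, the image of the graph of $f$ over $[-2,3]^m$ is then $z=|y|^2/2+O(\eta)$.

Fix $v$ such that $\int F_{\eta,v}\ge c_d-\eta$, and so small that the open set $\mathcal U$ of $\Lambda$ for which $v^{1/d}\Lambda$ has covering radius less than $\eta$ has measure at least $1-\eta$. This determines $\rho$ from $t$, with $\rho\to0$.

For each piece take a uniformly random translate of $(1+\vartheta)\rho'G^{-1/2}\Z^m$. For each of its points $x$ below the piece with $\Lambda_{x,\rho}\in\mathcal U$, take an $\eta$-patch of size at least $v^{-\beta}F_{\eta,v}(\Lambda_{x,\rho})$. Move it by less than $\eta$ into $T_{x,\rho}(t^{-1}\Z^d)$, and pull it back. Let $A\subset K\cap t^{-1}\Z^d$ be the union of these sets. By equidistribution and lower semicontinuity of $F_{\eta,v}1_{\mathcal U}$, for large $t$ the expected size of $A$ is at least
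\[
(c_d-O(\eta))(1+\vartheta)^{-m}(\Omega(K')-2\vartheta)W.
\]

It remains to show that $A$ is non-averaging. Let $a$ belong to a patch $P$, and use the coordinates $T_{x,\rho}$ of that patch. Every point of $A$ is within $O(\eta\rho^2)$ of $K'$ in the original coordinates, and so within $O(\eta)$ of it in the new ones. Thus any $b\in A$ with $e(a,b)\le\eta$ is within $O(\eta)$ of the convex set $K'\cap\{e(a,\cdot)\le C\eta\}$.

This convex set has a point within $O(\eta)$ of $a$. By the approximation to the paraboloid, all of its points within distance $1$ of $a$ are within $O(\sqrt\eta)$ of $a$. By convexity the whole set is, and hence so is $b$. For large $t$ all other patches are at distance at least $\vartheta/2$ from $a$. So every $b\in A\setminus P$ satisfies
\[
e(a,b)>\eta>\sum_{b'\in P}e(a,b')_-.
\]
On a set with mean $a$, the affine function $e(a,\cdot)$ sums to zero. Such a subset of $A\setminus\{a\}$ would therefore lie in $P$, which is non-averaging. Finally let $\eta\to0$ and then $\vartheta\to0$.
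\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
The normalized counting measures have bounded mass by \eqref{sharp}, so every sequence of them has a weak limit point. Lemmas \ref{lem:upper} and \ref{lem:lower} give the asymptotic formula with a supremum over $K'$. The lower bound of Theorem \ref{thm:box} forces $c_d>0$. For sets of asymptotically largest size, a limit $\mu$ has mass $c_d\sup\Omega(K')$. So the body $K'$ of Lemma \ref{lem:upper} attains the supremum, and the inequality of measures in that lemma is an equality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abb} H. L. Abbott, On the Erd\H os--Straus non-averaging set problem, \emph{Acta Math. Hungar.} 47 (1986), 117--119.
\bibitem{And} G. E. Andrews, A lower bound for the volume of strictly convex bodies with many boundary lattice points, \emph{Trans. Amer. Math. Soc.} 106 (1963), 270--279.
\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.
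\bibitem{BM} I. B\'ar\'any and J. Matou\v sek, The randomized integer convex hull, \emph{Discrete Comput. Geom.} 33 (2005), 3--25.
\bibitem{BP} I. B\'ar\'any and M. Prodromou, On maximal convex lattice polygons inscribed in a plane convex set, \emph{Israel J. Math.} 154 (2006), 337--360.
\bibitem{BV} I. B\'ar\'any and A. M. Vershik, On the number of convex lattice polytopes, \emph{Geom. Funct. Anal.} 2 (1992), 381--393.
\bibitem{Bosz} \'A. P. Bosznay, On the lower estimation of non-averaging sets, \emph{Acta Math. Hungar.} 53 (1989), 155--157.
\bibitem{CE} P. J. Cameron and P. Erd\H os, On the number of sets of integers with various properties, in \emph{Number Theory (Banff, 1988)}, de Gruyter, 1990, 61--79.
\bibitem{CHMZ} L. Chen, T. Hu, Y. Mao and G. Zhang, Dense subset sum in multi-dimension, arXiv:2607.10343.
\bibitem{CFP} D. Conlon, J. Fox and H. T. Pham, Homogeneous structures in subset sums and non-averaging sets, arXiv:2311.01416.
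\bibitem{ES} P. Erd\H os and A. S\'ark\"ozy, On a problem of Straus, in \emph{Disorder in Physical Systems}, Oxford Univ. Press, 1990, 55--66.
\bibitem{EStr} P. Erd\H os and E. G. Straus, Nonaveraging sets II, \emph{Colloq. Math. Soc. J\'anos Bolyai} 4 (1970), 405--411.
\bibitem{KL} R. Kannan and L. Lov\'asz, Covering minima and lattice-point-free convex bodies, \emph{Ann. of Math.} 128 (1988), 577--602.
\bibitem{KM} D. Y. Kleinbock and G. A. Margulis, On effective equidistribution of expanding translates of certain orbits in the space of lattices, arXiv:math/0702433.
\bibitem{MS} J. Marklof and A. Str\"ombergsson, The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems, \emph{Ann. of Math.} 172 (2010), 1949--2033.
\bibitem{PZ} H. T. Pham and D. Zakharov, Sharp bound for the Erd\H os--Straus non-averaging set problem, \emph{Geom. Funct. Anal.} (2025); arXiv:2410.14624.
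\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015), 925--992.
\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{Str} E. G. Straus, Nonaveraging sets, \emph{Proc. Sympos. Pure Math.} 19 (1971), 215--222.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge Univ. Press, 2006.
\end{thebibliography}

\end{document}
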